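\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{float}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\floatstyle{boxed}
\newfloat{Problem}{H}{prb}
\newfloat{Protocol}{H}{prt}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\Out}{\mathsf{Zero}}
\newcommand{\Patrascu}{P\u{a}tra\c{s}cu}
\newcommand{\Tarnita}{Tarni\c{t}\u{a}}

\title{An $\Omega((\log n/\log\log\log n)^2)$ Bit-Probe Lower Bound\\ for Dynamic Boolean Data Structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

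\begin{document}
\maketitle

\begin{abstract}
Ko [FOCS 2026] proved that the Multiphase Problem with Inner Product requires $\Omega((\log n/\log\log n)^2)$ probes per operation when cells have $\Theta(\log n)$ bits. To our knowledge, nothing higher was known for an explicit dynamic Boolean problem even with one-bit cells, where this bound goes back to \Patrascu\ and \Tarnita. For cells of $w$ bits we prove
\[
\max\{t_u,t_q\}=\Omega\left(\left(\frac{\log n}{\log(w+\log\log n)}\right)^2\right),
\]
which is $\Omega((\log n/\log\log\log n)^2)$ in the bit-probe model. The bound holds for Inner Product and for Disjointness, with amortized insertions and bounded error, when the time of the query is not announced. We also show that $O((\log n/\log\log n)^2)$ bit probes per update force $\log^{2+\Omega(1)}n$ bit probes per query.

The proof samples short stretches of the update computation in place of memory cells, and it never transmits the address of a sampled cell. It gives a lifting theorem for a class of hard functions. We show that the displayed bound is optimal for this class whenever $\log\log\log n\le w=O(\log n)$. In particular, we do not improve Ko's bound on $\max\{t_u,t_q\}$ at $w=\Theta(\log n)$.
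\end{abstract}

\section{Introduction}

In the cell-probe model \cite{Yao81}, a data structure keeps its state in cells of $w$ bits and pays only for the cells that it accesses. Two word sizes have received most of the attention: $w=\Theta(\log n)$, which models a RAM, and $w=1$, the \emph{bit-probe} model, which measures how many bits an operation must touch. For a dynamic problem, one wants to bound the update time $t_u$ and the query time $t_q$ from below.

Short cells should make this task easier, and for a long time they did (Table~\ref{tab:history}). \Patrascu\ and \Tarnita\ \cite{PT07} proved an $\Omega((\log n/\log\log n)^2)$ bit-probe bound for a Boolean problem when the record for long cells was $\Omega(\log n)$ \cite{PD06}. Larsen \cite{Lar12} reached the same quantity for long cells and long answers. After the work of Larsen, Weinstein and Yu \cite{LWY20}, Ko \cite{Ko26a} reached it for long cells and one-bit answers. Viola asks for an explicit Boolean problem that needs time $\log^2 n$ \cite[Open Question 15.24]{Vio26}. At both word sizes, the known bounds miss this target by a factor $(\log\log n)^2$.

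\begin{table}[h]
\centering
\begin{tabular}{lll}
\hline
Reference & Word size & Bound on $\max\{t_u,t_q\}$\\
\hline
\cite{FS89} & $\Theta(\log n)$ & $\Omega(\log n/\log\log n)$\\
\cite{PD06} & $\Theta(\log n)$ & $\Omega(\log n)$\\
\cite{PT07} & $1$ & $\Omega((\log n/\log\log n)^2)$\\
\cite{LWY20} & $\Theta(\log n)$ & $\widetilde\Omega(\log^{3/2}n)$\\
\cite{Ko26a} & $\Theta(\log n)$ & $\Omega((\log n/\log\log n)^2)$\\
This paper & $1$ & $\Omega((\log n/\log\log\log n)^2)$\\
This paper & $w\ge\log\log n$ & $\Omega((\log n/\log w)^2)$\\
\hline
\end{tabular}
\caption{Lower bounds for explicit dynamic Boolean problems.}\label{tab:history}
\end{table}

In this paper we determine how Ko's bound improves as the cells get shorter. In the bit-probe model, the distance to $\log^2n$ drops from $(\log\log n)^2$ to $(\log\log\log n)^2$.

\subsection{Our Contribution}

We use \Patrascu's Multiphase Problem \cite{Pat10}, in the insertion form of \cite{Ko26c}.

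\begin{Problem}
\begin{itemize}
\item Sets $S_1,\dots,S_m\subseteq[n]$ are preprocessed at no cost.
\item Elements are inserted one at a time into an initially empty set $X\subseteq[n]$. The number of insertions is not announced.
\item A query $q\in[m]$ asks for $|S_q\cap X|\bmod 2$ (Inner Product), or whether $S_q\cap X$ is empty (Disjointness).
\end{itemize}
\caption{The Multiphase Problem}\label{prob:multi}
\end{Problem}

Data structures may be randomized with error $1/3$, the update time $t_u\ge1$ is amortized, and both times are expected. Throughout, $m\ge n$ and $t_uw\le n^{c_0}$ for a small absolute constant $c_0>0$. We write
\[
W:=w+\log\log n,\qquad \lambda:=2+\frac{t_uW}{\log^2 n}.
\]

\begin{theorem}\label{thm:main}
For every $w\ge1$, every data structure for Problem~\ref{prob:multi}, with Inner Product or Disjointness, has
\[
t_q=\Omega\left(\frac{\log n}{\log\lambda}\cdot\frac{\log n}{\min\{W,\ \log(\lambda\log\log n)\}}\right).
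\]
Consequently $\max\{t_u,t_q\}=\Omega((\log n/\log W)^2)$.
\end{theorem}

The trade-off of \cite{Ko26a} is $t_q=\Omega((\log n/\log(t_uw))^2)$. Even if one substitutes $w=1$, it gives only $\Omega((\log n/\log\log n)^2)$ for the maximum, because $t_u$ remains in the denominator. Theorem~\ref{thm:main} gives more for every $w=(\log n)^{o(1)}$.

Once $t_uW$ falls below $\log^2n$, the query time grows quickly.

\begin{theorem}\label{thm:fast}
In the same setting, suppose that $t_uW\le\log^2n$. Then, for an absolute constant $c>0$,
\[
t_q=\Omega\left(\frac{2^{c\zeta}\log^2n}{\log\log\log n}\right),\qquad\text{where }\ \zeta:=\min\left\{\frac{\log^2n}{t_uW},\ \frac{\log n}{\sqrt{t_u}}\right\}.
\]
In particular, $w=1$ and $t_u=O((\log n/\log\log n)^2)$ imply $t_q\ge\log^{2+\Omega(1)}n$.
\end{theorem}

These two theorems use that an update names an element and that the query can come at any time. In \cite{Ko26a}, all $n$ bits of $X$ arrive before the query. For that schedule we obtain a smaller improvement, which applies to slow updates.

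\begin{theorem}\label{thm:original}
Suppose that the $n$ bits of $X$ arrive in order, each with worst-case time $t_u$, and that an Inner Product query follows the last bit. With $\nu:=t_uw\log n$,
\[
t_q=\Omega\left(\frac{\log n}{\log\nu}\cdot\frac{\log n}{\min\{W,\log\nu\}}\right).
\]
\end{theorem}

At $w=\Theta(\log n)$ this is the main theorem of \cite{Ko26a}, with bounded error. At $w=1$ and $t_u=2^{\sqrt{\log n}}$ it gives $\Omega(\log^{3/2}n/\log\log n)$, where the earlier formula gives $\Omega(\log n)$.

\paragraph{General Lifting Theorem}
Theorems~\ref{thm:main} and~\ref{thm:fast} hold for every function that is \emph{hard} in the sense of Definition~\ref{def:hard}. Informally, the answers on a small collection of update sequences must look independent, unless the collection is degenerate. For this class our dependence on $w$ is the right one.

\begin{theorem}\label{thm:optimal}
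For every $1\le w=O(\log n)$, some hard function has a deterministic data structure with
\[
\max\{t_u,t_q\}=O\left(\frac{\log^2n}{\log W\cdot\min\{w,\log W\}}\right).
\]
For $w\ge\log\log\log n$, its complexity is therefore $\Theta((\log n/\log W)^2)$.
\end{theorem}

\subsection{Applications}

\begin{Problem}
\begin{itemize}
\item An update sets one bit of $M\in\F_2^{n\times n}$, $X\in\F_2^n$ or $Y\in\F_2^n$. All bits are initially zero.
\item The only query asks for $Y^{\mathsf T}MX$.
\end{itemize}
\caption{Dynamic Bilinear Form}\label{prob:bilinear}
\end{Problem}

\begin{Problem}
\begin{itemize}
\item A directed acyclic graph on $O(n)$ vertices is preprocessed, and updates insert edges.
\item A query asks whether there is a path between two given vertices or, in the parity version, whether the number of such paths is odd.
\end{itemize}
\caption{Incremental Reachability and Path Parity}\label{prob:graph}
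\end{Problem}

\begin{corollary}
Problem~\ref{prob:bilinear} with worst-case update time, and Problem~\ref{prob:graph} with amortized update time, require $\Omega((\log n/\log\log\log n)^2)$ bit probes per operation.
\end{corollary}
\begin{proof}
Take $m=n$. For Problem~\ref{prob:bilinear}, enter the sets as the rows of $M$ during preprocessing. To answer query $q$, set $Y_q=1$ and evaluate the form. For Problem~\ref{prob:graph}, take a source, a vertex for each element and a vertex for each set, with edges from each element to the sets that contain it. Inserting $i$ adds an edge from the source to $i$.
\end{proof}

Problem~\ref{prob:bilinear} maintains a single polynomial-time Boolean function under bit changes. It is thus a dynamic language membership problem, the setting of the bound in \cite{PT07}.

\subsection{Previous Works}

\paragraph{Epochs and Information Transfer}
Fredman and Saks \cite{FS89} cut the updates into epochs of geometrically growing length and charge each probe of a query to one epoch. \Patrascu\ and Demaine \cite{PD06} observe that an interval of operations can be replayed from the cells that it reads from an earlier interval. \Patrascu\ and \Tarnita\ \cite{PT07} bring this idea to the chronogram. By averaging over the query time, they bound what the later updates read from an epoch. For short cells they identify such a read by its position in the computation. Our treatment of the updates that follow an epoch is theirs.

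\paragraph{Cell Sampling and Verification}
Larsen \cite{Lar12} applies cell sampling \cite{PTW10} inside an epoch to get a nearly logarithmic bound per epoch. Ko \cite{Ko26a}, building on \cite{KW20,Ko25}, handles Boolean answers with a 2.5-round game in which the simulated query is verified. We use this game.

We also use two of its later refinements. One is the one-sided analysis that covers Disjointness \cite{Ko26b}. The other is the equalization of acceptance probabilities, which covers bounded error \cite{Ko26c,Ko26d}. Amortized updates are treated in \cite{Ko26c}, and tight bounds are now known for a sparse Multiphase Problem \cite{Ko26d} and for range parity \cite{RP26}. All of these bounds on $\max\{t_u,t_q\}$ have order $(\log n/\log\log n)^2$. The term $W$ in the minimum of Theorem~\ref{thm:main} is a dynamic counterpart of the static bit-probe bound in \cite{Ko25}.

\subsection{Technical Contribution: Sampling Without Addresses}

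\paragraph{The Core Challenge}
An epoch of $k$ insertions has $\Theta(k\log n)$ bits of entropy, and Bob's message to Alice must be shorter than that. But the epoch may write $kt_u$ cells, and each has an address of $\log n$ bits even when $w=1$. So Bob can send only about a $1/t_u$ fraction of them. When $t_u$ is near $\log^2n$, this sampling rate costs a factor $\log\log n$.

\paragraph{Our Key Insight}
We cut the epoch into \emph{windows} that make about the same number of probes, and we sample windows. Alice replays a sampled window herself, and so learns everything that it writes, addresses included. Besides its insertions, she needs only the words that it reads from other parts of the epoch. For polylogarithmic $t_u$, each costs $O(W)$ bits.

A given probe is likely to cross between windows of one epoch at only $O(\log\log n)$ of the $\Theta(\log n)$ dyadic scales. Hence all the windows together cost just $O(\lambda\log\log n)$ times the entropy of the epoch. For $w=1$ and $t_u\le\log^2n$, a sampling rate of $1/\mathrm{poly}(\log\log n)$ is then affordable. An amortized update may be too long to fit in a window. Such updates are also rare at a typical scale, and we sample their cells under hashed names.

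\paragraph{The Complete Argument}
Section~\ref{sec:count} counts the probes that Bob must pay for. Section~\ref{sec:sim} turns a fast data structure into a protocol. Section~\ref{sec:game} gives a short lower bound for the game, and Section~\ref{sec:end} chooses the parameters.

\subsection{Why Not \texorpdfstring{$\Omega(\log^2 n)$}{log-squared}?}

The natural goal is $\max\{t_u,t_q\}=\Omega(\log^2n)$, and we do not reach it. Theorem~\ref{thm:optimal} shows that it is false for hard functions in general, even at $w=1$, where one of them has complexity $O(\log^2n/\log\log\log n)$. It also shows that Ko's bound is optimal for hard functions at $w=\Theta(\log n)$. A proof of $\Omega(\log^2 n)$ for Inner Product must therefore use more than Definition~\ref{def:hard}. See \cite[Section 1.5]{Ko26a} for other barriers at this scale. For hard functions at $w=1$, a gap of one factor $\log\log\log n$ remains open.

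\section{Preliminaries}

Logarithms are binary, and $n$ is sufficiently large.

\subsection{The Model}

A probe reads a cell and may then overwrite it. Addresses may have up to $n^{c_0}$ bits, whatever the value of $w$. Operations share a random string and know the number of earlier updates. All other state is kept in memory. On every input, the first $j$ updates make at most $jt_u$ probes in expectation, for each $j$, and the query makes at most $t_q$ probes in expectation.

By taking the majority of constantly many copies, we assume that the error is at most $10^{-4}$. We also assume that every update makes at least one probe and that the query does not write. These assumptions cost constant factors.

\subsection{Concentration and Encoding}

\begin{fact}[Hoeffding and Chernoff bounds]\label{fact:hoeffding}
The average of $r$ independent variables, each confined to an interval of length $1$, exceeds its mean by $\delta$ with probability at most $e^{-2\delta^2r}$. A sum of independent bits with mean at most $\mu$ exceeds $2\mu$ with probability at most $e^{-\mu/3}$.
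\end{fact}

\begin{fact}\label{fact:list}
Let $D\ge2$ be a power of two. A sorted list of $z$ numbers from $[P]$, each carrying a $w$-bit word, has a prefix-free encoding with $O(1+z(w+\log D)+P/D)$ bits.
\end{fact}
\begin{proof}
Write $z$ in unary. Divide each gap between consecutive numbers by $D$, and write the quotient in unary and the remainder in binary. Then write the words.
\end{proof}

\section{Main Proof}

\paragraph{Updates as Symbols}
Let $B=2^L$ satisfy $\sqrt n/2<B\le\sqrt n$. Let $f(S,u)$ be a Boolean function of a \emph{row} $S$ and a sequence $u$ of at most $B$ symbols from $[B]$. In the problem $\mathcal P_f$, rows $S_{\tau,q}$ for $\tau,q\in[B]$ are preprocessed. Each update, or \emph{step}, appends a symbol to $u$. A query $q$ after $\tau$ steps asks for $f(S_{\tau,q},u)$.

Regard $[B]^2$ as a subset of $[n]$, and let step $\sigma$ insert $(\sigma,u_\sigma)$. Call the resulting set $X_u$. Problem~\ref{prob:multi} then contains $\mathcal P_f$, for $f=|S\cap X_u|\bmod2$ and for $f=\one[S\cap X_u\ne\emptyset]$ respectively.

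\paragraph{Epochs}
Fix integers $\beta\ge2$ and $\gamma\ge1$ with $\rho:=\beta\gamma\le B^{0.01}$. Let $\cK$ be the set of powers of $\rho$ in $[B^{0.2},B^{0.28}]$, and let $h:=|\cK|=\Theta(L/\log\rho)$. Going backward from a query time $\tau>B/2$, lay out $\gamma$ consecutive intervals of each length in $\cK$, shortest first. These are the $\ell:=\gamma h$ \emph{epochs}.

The \emph{suffix} of an epoch $A$ consists of the steps after $A$, up to $\tau$. We always write $k$ for the length of $A$ and $y$ for the length of its suffix. Summing a geometric series gives
\begin{equation}\label{eq:suffix}
y\le(\gamma-1+2/\beta)k,\qquad k+y\le2\gamma k\le B^{0.3}.
\end{equation}

\paragraph{Hard Functions}
Put $N:=\lceil B^{0.1}\rceil$ and $\eta:=B^{-0.04}$.

\begin{definition}\label{def:spread}
A random function $g:[B]^k\to\{0,1\}$ is \emph{$\theta$-spread} if each sequence of fewer than $N$ points can be assigned a set of at most $B^{3k/4}$ \emph{forbidden} points so that the following holds. Call $x_1,\dots,x_N$ \emph{admissible} if no $x_j$ is forbidden by $x_1,\dots,x_{j-1}$. For every admissible sequence, $g$ can be coupled with independent Bernoulli$(\theta)$ bits $\xi_1,\dots,\xi_N$ so that $\Pr[g(x_j)<\xi_j]\le\eta$ for all $j$.
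\end{definition}

\begin{definition}[Hard Functions]\label{def:hard}
The function $f$ is \emph{hard} if for all $\beta,\gamma$ as above there is a $\theta\ge B^{-0.02}$ with the following property. For each $\tau\in(B/2,B]$ there are a random row $S$ and Boolean functions $g_A(S,u)\le f(S,u)$, one for each epoch, such that for every $u\in[B]^\tau$:
\begin{enumerate}
\item[(i)] $\Pr_S[f(S,u)=0]\ge1/2$;
\item[(ii)] $\E_S\big[(\frac1\ell\sum_Ag_A(S,u))^2\big]\le25\theta^2$;
\item[(iii)] for each $A$, if the symbols outside $A$ are fixed as in $u$, then $g_A(S,\cdot)$ is a $\theta$-spread function of the symbols in $A$.
\end{enumerate}
\end{definition}

\begin{theorem}[Lifting Theorem]\label{thm:lifting}
The bounds of Theorems~\ref{thm:main} and~\ref{thm:fast} hold for $\mathcal P_f$ whenever $f$ is hard.
\end{theorem}

Theorems~\ref{thm:main} and~\ref{thm:fast} follow from this theorem and the next lemma.

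\begin{lemma}\label{lem:hard}
Inner Product and Disjointness are hard. For Inner Product, $u\mapsto X_u$ may be any map that is injective on the sequences of each length.
\end{lemma}
\begin{proof}
For Inner Product, take $S$ uniform, $g_A=f$ and $\theta=1/2$. Conditions (i) and (ii) are immediate. Forbid a point if its vector $X_u\in\F_2^n$ lies in the span of the vectors of its predecessors. This forbids at most $2^N\le B^{3k/4}$ points. On an admissible sequence, the values of $f$ are independent uniform bits.

For Disjointness, take $\theta=1/(5\ell)$. For each epoch $A$, put each element of $A\times[B]$ into $S$ independently with probability $1/(2|A|\ell)$. Let $g_A$ indicate that $S\cap X_u$ meets $A\times[B]$. The $g_A$ are independent and their sum has mean at most $1/2$, hence second moment at most $1$. This gives (i) and (ii).

Call a position of $x\in[B]^k$ \emph{old} if some predecessor has the same symbol there, and forbid $x$ if more than $k/2$ positions are old. This forbids at most $2^k(NB)^{k/2}\le B^{3k/4}$ points. In an admissible sequence, each $x_j$ has at least $k/2$ elements that no predecessor has. These sets of new elements are disjoint. So $S$ meets them independently, each with probability at least $1-e^{-1/(4\ell)}\ge\theta$. This gives (iii).
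\end{proof}

\paragraph{The Experiment}
Fix a hard $f$ and a data structure for $\mathcal P_f$. Draw the following independently:
\begin{itemize}
\item each row $S_{\tau',q'}$ from the distribution that Definition~\ref{def:hard} gives for $\tau'$, with arbitrary fixed rows for $\tau'\le B/2$;
\item $B$ uniform symbols, and the coins of the data structure;
\item a uniform time $\tau\in(B/2,B]$, a uniform query $q\in[B]$, and a uniform index in $[\ell]$, which selects an epoch $A$.
\end{itemize}
The query is evaluated on the memory after step $\tau$. For counting purposes, all $B$ steps are executed. Write $x\in[B]^k$ for the symbols in $A$, and $\Out$ for the indicator that the query outputs $0$.

\paragraph{Communication Model}
We use the game of \cite{Ko26a}, with a score as Bob's output.

\begin{Protocol}
\begin{itemize}
\item Alice holds the rows, Bob holds $x$, and Merlin holds both.
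\item Merlin sends Bob a string $U$ of at most $B^{0.4}$ bits.
\item Bob, who does not know $q$, sends Alice a message $\Phi$. It is a string of at most $kL/8$ bits or an abort symbol.
\item Alice learns $q$ and sends Bob a string $a_q$ of at most $B^{0.01}$ bits.
\item Bob outputs a score $Z=Z(x,U,a_q)\in[0,1]$.
\end{itemize}
\caption{The 2.5-Round Game}\label{prot:game}
\end{Protocol}

\subsection{Counting Probes}\label{sec:count}

Let $\Lambda$ be the least power of two with $\Lambda\ge400\gamma t_uwL^2$, and put $w':=w+\log\Lambda$. We assume that $\Lambda$ and the address length are at most $B^{0.001}$. All our choices of parameters will satisfy this.

The \emph{source} of a probe is the step that made the previous update probe to the same cell, if there is one. Let $C(\sigma)$ be the number of probes made by the steps before $\sigma$. Put $b:=\lfloor k/\Lambda^2\rfloor$, and draw a uniform offset $o\in\{0,\dots,b-1\}$.

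A step of $A$ is \emph{heavy} if it makes more than $b$ probes. The other steps of $A$ are grouped into \emph{windows} according to the value of $\lfloor(C(\sigma)+o)/b\rfloor$. The steps with a given value are consecutive, and only the last of them can be heavy. So a window is an interval of at most $b$ steps, and it makes at most $2b$ probes. We distinguish two kinds of probes.
\begin{itemize}
\item A probe is \emph{inherited} if it is made in the suffix and its source is in $A$.
\item A probe is \emph{exposed} if it is made by a heavy step, or if it is made in a window and its source is in $A$ but outside that window.
\end{itemize}
Let $I$ and $J$ be the numbers of inherited and exposed probes. Call the execution \emph{regular} if $A$ and its suffix together make at most $\Lambda k$ probes.

\begin{lemma}\label{lem:count}
The execution is regular with probability at least $0.99$. Moreover, with $\mu:=2/\beta$ if $\gamma=1$ and $\mu:=1$ otherwise,
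\[
\E\left[\frac Ik\right]=O\left(\frac{\mu t_u\log\rho}{L}\right),\qquad
\E\left[\one[\text{\rm regular}]\cdot\frac Jk\right]=O\left(\frac{t_u\log(\rho\Lambda)}{L}\right).
\]
\end{lemma}
\begin{proof}
The execution of the $B$ steps is independent of $\tau$, the epoch index and $o$, and it makes at most $Bt_u$ probes in expectation. We fix this execution and bound the contribution of one probe, made at step $\sigma$. Each value of $\tau$ has probability $2/B$, and $k$ is uniform in $\cK$.

Given the epoch index, $\sigma$ lies in $A$ or its suffix for at most $2\gamma k$ values of $\tau$. So these steps make at most $4\gamma kt_u\le\Lambda k/100$ probes in expectation. Markov's inequality gives the first claim.

Suppose that the source is $\sigma-d$. The probe can be inherited only if $d\le2\gamma k$, and then for at most $\min\{d,k,y\}\le\min\{d,\mu k\}$ values of $\tau$. Its contribution to $\E[I/k]$ is at most
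\[
\frac2{Bh}\sum_{k\in\cK,\ k\ge d/(2\gamma)}\min\{d/k,\mu\}.
\]
The first term of the sum is at most $\mu$. In the second term $d/k\le2\gamma/\rho\le\mu$, and from there on $d/k$ at least halves at each term. So the sum is at most $3\mu$, and $\E[I/k]\le6\mu t_u/h$.

For exposed probes, let $v_1$ be the number of probes of step $\sigma$. Let $v_2:=C(\sigma)-C(\sigma-d)$, or $v_2:=0$ if there is no source. If the probe is exposed in a regular execution, then $\sigma\in A$, which has probability at most $2k/B$. In addition, one of the following holds:
\begin{itemize}
\item $b<v_1\le\Lambda k$;
\item $v_2\le\Lambda k$, and $\lfloor(C(\cdot)+o)/b\rfloor$ differs at $\sigma$ and $\sigma-d$.
\end{itemize}
The two rounded values differ with probability $\min\{1,v_2/b\}$ over $o$. Since $b\ge k/(2\Lambda^2)$, the contribution of the probe is at most $\frac2{Bh}(\psi(v_1)+\psi(v_2))$, where
\[
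\psi(v):=\sum_{k\in\cK,\ k\ge v/\Lambda}\min\{1,2\Lambda^2v/k\}\le\frac{\log(2\Lambda^3)}{\log\rho}+3.
\]
Here we counted the lengths $k\le2\Lambda^2v$ and summed a geometric series over the rest. Summing over the probes proves the last claim.
\end{proof}

\subsection{Simulation Theorem}\label{sec:sim}

Let $\eps>0$ be a sufficiently small absolute constant. We say that the data structure has \emph{price} $\kappa$, for the chosen $\beta$ and $\gamma$, in either of the following cases.
\begin{itemize}
\item[(S)] $\kappa=\log(1/p)$ for some $p\le1/2$, and with probability at least $0.97$ the execution is regular, $Iw'\le\eps kL$, and $p(kL+Jw')\le\eps kL$.
\item[(G)] $\kappa=w+\log L$ and $\gamma=1$, and with probability at least $0.97$ the execution is regular and $Iw'\le\eps kL$.
\end{itemize}
In case (S) Bob will sample, and in case (G) Alice will guess.

Add to the experiment a uniformly random function $\varphi$ from addresses to $[\Lambda^3k]$. A \emph{run} is an outcome of the experiment, including $o$ and $\varphi$. The public coins of the protocol are $\tau$, $A$, the symbols outside $A$, the coins of the data structure, $o$, $\varphi$, and further coins that are independent of the run.

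\begin{theorem}[Simulation Theorem]\label{thm:sim}
Suppose that the data structure has price $\kappa$ and that $t_q\le\eps\ell L/\kappa$. Then there are a protocol for the game, a number $\pi\ge B^{-0.01}$, and a set $G$ of runs with $\Pr[G]\ge0.9$, such that for every run
\begin{equation}\label{eq:sim}
\frac\pi2\cdot\one[G]\cdot\Out\ \le\ \E[Z\mid\text{\rm run}]\ \le\ \pi\cdot\Out.
\end{equation}
\end{theorem}

\begin{proof}
Put $t^*:=\lfloor L/(300\kappa)\rfloor$. A \emph{hit} is a probe of the query whose source is in $A$. A cell is \emph{heavy} if its last probe before the query was made by a heavy step. An address $c$ \emph{collides} if $\varphi(c)=\varphi(c')$ for a heavy cell $c'\ne c$.

Let $G$ be the event in (S) or (G), together with three conditions on the query: it makes at most $\gamma L^2$ probes, it has at most $t^*$ hits, and it probes no colliding address. The first fails with probability at most $\eps$, since $t_q\le\eps\gamma L^2$. The epochs are disjoint, so the expected number of hits is at most $t_q/\ell$, and the second fails with probability at most $300\eps$. Given a regular execution and the first condition, the third fails with probability at most $\Lambda\cdot\Lambda k/(\Lambda^3k)=1/\Lambda$. Hence $\Pr[G]\ge0.9$.

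\emph{Step 1: Merlin's message.}
If the execution is not regular, Merlin says so and Bob aborts. An abort always gives $Z=0$. Otherwise, $U$ lists the windows and all probes of $A$ and its suffix, each with its step, address, and contents before and after. This takes $O(\Lambda k(B^{0.001}+w+L))\le B^{0.4}$ bits.

\emph{Step 2: replaying an interval.}
Alice can compute the memory at the start of $A$. Let $V$ be a window or the suffix. The \emph{record} of $V$ lists those probes of $V$ whose source is in $A\setminus V$. Each is given by its position among the probes of $V$ and by the word that it reads. The record of a window also gives its endpoints and its symbols.

From the record, Alice can replay $V$ probe by probe. Indeed, an unlisted probe goes either to a cell already probed in $V$, whose content she has just computed, or to a cell untouched since the start of $A$. She thus learns which cells $V$ probes and what it leaves in them.

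Apply Fact~\ref{fact:list} with $D=\Lambda$. The record of the suffix has $O(k+Iw')$ bits. If a window $V$ makes $P_V$ probes, of which $J_V$ are exposed, then the length of its record is
\begin{equation}\label{eq:record}
O(|V|L+J_Vw'+P_V/\Lambda).
\end{equation}

\emph{Step 3: the protocol in case (S).}
The \emph{items} are the windows and the heavy cells. An address whose last probe before the query was in $A$ \emph{needs} one item: the cell itself if it is heavy, and otherwise the window of that last probe. From $U$, Bob can tell which addresses collide and which items they need.

\begin{Protocol}
\begin{enumerate}
\item Bob numbers the items and samples each independently with probability $p$, using public coins. He sends the records of the suffix and of the sampled windows. He also sends the sorted list of the values $\varphi(c)$ of the sampled heavy cells, with their contents. If all this exceeds $kL/8$ bits, he aborts.
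\item Alice simulates the query for at most $\gamma L^2$ probes. She answers a probe to $c$ by the first rule that applies.
\begin{enumerate}
\item If the suffix probes $c$, use the content that it leaves.
\item If $\varphi(c)$ is listed, use the first content listed with it.
\item If a sampled window probes $c$, use the content left by the last such window.
\item Use the content at the start of $A$.
\end{enumerate}
She sends the addresses and the output, if there is one.
\item Let $z$ be the number of distinct items needed by these addresses. Bob sets $Z=p^{t^*-z}$ if the output is $0$, no address collides, $z\le t^*$, and all $z$ items were sampled. Otherwise $Z=0$.
\end{enumerate}
\caption{Sampling Windows}
\end{Protocol}

Suppose that $c$ does not collide and that the item it needs, if any, was sampled. Then Alice uses the true content of $c$. The four rules cover, in order, a last probe in the suffix, in a heavy step, in a window, and before $A$ or never. By induction on the probes, Alice's simulation passes Bob's tests if and only if the true query halts within $\gamma L^2$ probes and passes them. In that case the two executions coincide.

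Fix a run, and let $z$ be the number of items needed by the true query. They are all sampled with probability $p^z$. The upper bound in \eqref{eq:sim} follows with $\pi:=p^{t^*}\ge B^{-0.01}$.

For the lower bound, take a run in $G$, so that $z\le t^*$, and condition on these $z$ items being sampled. It remains to show that Bob aborts with probability at most $1/2$. By Fact~\ref{fact:list} with $D=\Lambda^3$, the list of heavy cells costs $O(k)$ bits plus $O(w')$ per entry. Together with \eqref{eq:record}, this shows that all items combined cost $O(kL+Jw')$ bits, and that a single item costs $O(b\Lambda)=O(k/\Lambda)$. The $z\le\Lambda$ needed items therefore cost $O(k)$. So the conditional expectation of the message length is
\[
O\big(k+Iw'+p(kL+Jw')\big)=O(k+\eps kL)\le kL/16.
\]
Markov's inequality finishes case (S).

\emph{Step 4: the protocol in case (G).}
Bob sends only the record of the suffix, and aborts if it is too long. This does not happen on $G$. The public coins select a uniform partial function from $[L^2]$ to $\{0,1\}^w$ that is defined on at most $t^*$ positions. Let $1/\pi$ be the number of such functions, so that
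\[
1/\pi\le(1+L^22^w)^{t^*}\le2^{3\kappa t^*}\le B^{0.01}.
\]
Alice simulates the query for at most $L^2$ probes. She uses the guessed words at the guessed positions, and rules (a) and (d) elsewhere. She again sends the addresses and the output.

Bob sets $Z=1$ if the output is $0$ and the guess gives exactly the positions and true contents of those addresses in her list that were last probed in $A$. Otherwise $Z=0$. As before, $Z=1$ implies that the simulation is the true execution. So at most one guess gives $Z=1$, and none does if $\Out=0$. On $G$ with $\Out=1$, exactly one does. This proves \eqref{eq:sim}.

In both cases, Alice sends $O(\Lambda B^{0.001})\le B^{0.01}$ bits.
\end{proof}

\subsection{2.5-Round Communication Game Lower Bound}\label{sec:game}

The next lemma replaces the information-theoretic analyses of \cite{Ko26a,Ko26b}. It compares $N$ inputs on which Bob sends the same message. Alice's reply is common to all of them, and it is too short to predict $N$ independent answers.

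\begin{lemma}\label{lem:game}
Let $k\in[B^{0.2},B^{0.28}]$. Suppose that Alice's input determines independent copies $g_1,\dots,g_B$ of a $\theta$-spread function, and that $x$ and $q$ are uniform and independent of each other and of her input. Then every deterministic protocol for the game satisfies
\[
\E[Z\cdot g_q(x)]\ge\theta\,\E[Z]-3\eta.
\]
\end{lemma}
\begin{proof}
Given Alice's input, $\Phi$ partitions $[B]^k$ into at most $4B^{k/8}$ classes. Draw $x_1$ uniformly, and draw $x_2,\dots,x_N$ independently and uniformly from its class. Each $x_j$ is uniform given Alice's input. The expected reciprocal of the size of the class is at most $4B^{k/8}/B^k$. So $x_1,\dots,x_N$ fails to be admissible with probability at most $4NB^{-k/8}$.

Let $U_j$ be Merlin's message on $x_j$. Alice's messages $a_1,\dots,a_B$ are the same for all the $x_j$. Therefore $\E[Z(\theta-g_q(x))]=\E[\Gamma]$, where
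\[
\Gamma:=\frac1{BN}\sum_{q=1}^B\sum_{j=1}^NZ(x_j,U_j,a_q)\,(\theta-g_q(x_j)).
\]
We bound $\Gamma$ simultaneously for all admissible sequences and all strings $U_j,a_q$ of the permitted lengths.

Fix an admissible sequence. Apply the coupling of Definition~\ref{def:spread} independently for each $q$, obtaining independent bits $\xi_{q,j}$. For any strings $U_j,a_q$,
\[
\Gamma\le\frac1{BN}\sum_{q,j}Z(x_j,U_j,a_q)(\theta-\xi_{q,j})+\frac1{BN}\sum_{q,j}\one[g_q(x_j)<\xi_{q,j}].
\]
For fixed strings, the first term exceeds $\eta/2$ with probability at most $\exp(-\eta^2BN/2)\le\exp(-B^{1.02}/2)$, by Fact~\ref{fact:hoeffding}. There are $2^{O(B^{1.01})}$ choices of the strings. The second term does not depend on the strings. It is an average of $B$ independent variables in $[0,1]$ with mean at most $\eta$, so it exceeds $2\eta$ with probability at most $\exp(-2B^{0.92})$.

Thus, for a fixed admissible sequence, the probability that some strings give $\Gamma>2.5\eta$ is at most $\exp(-B^{0.9})$. There are at most $B^{kN}\le2^{B^{0.4}}$ sequences. Since $\Gamma\le1$ always,
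\[
\E[\Gamma]\le2.5\eta+2^{B^{0.4}}\exp(-B^{0.9})+4NB^{-k/8}\le3\eta.\qedhere
\]
\end{proof}

\subsection{The Main Contradiction}\label{sec:end}

\begin{proposition}\label{prop:price}
If $f$ is hard and the data structure has price $\kappa$, then $t_q>\eps\ell L/\kappa$.
\end{proposition}
\begin{proof}
Suppose not, and take the protocol of Theorem~\ref{thm:sim}. Write $f$ and $g_A$ for the values on the queried row and the first $\tau$ symbols. For every fixing of the public coins, Lemma~\ref{lem:game} applies by condition (iii). By condition (i), $\Pr[\Out=1]\ge1/2-10^{-4}$. Averaging over the public coins and using both sides of \eqref{eq:sim}, we get
\[
\pi\,\E[\Out\cdot g_A]\ \ge\ \E[Z\cdot g_A]\ \ge\ \theta\cdot\frac\pi2\left(\frac12-10^{-4}-0.1\right)-3\eta.
\]
Since $\pi\theta\ge B^{-0.03}$ and $\eta=B^{-0.04}$, it follows that $\E[\Out\cdot g_A]\ge0.19\,\theta$.

On the other hand, $\Out$ does not depend on the choice of the epoch, and $g_A\le f$. Also, $\Out\cdot f=1$ means that the query errs. The Cauchy--Schwarz inequality and condition (ii) give
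\[
\E[\Out\cdot g_A]=\E\Big[\Out\cdot f\cdot\frac1\ell\sum_{A'}g_{A'}\Big]\le\sqrt{10^{-4}}\cdot5\theta=0.05\,\theta,
\]
a contradiction.
\end{proof}

The uniform distribution of $\tau$ was used only in Lemma~\ref{lem:count}. Proposition~\ref{prop:price} remains true if $\tau$ is fixed to $B$.

\begin{proof}[Proof of Theorem~\ref{thm:lifting}]
Recall that $L=\Theta(\log n)$ and $w+\log L=\Theta(W)$. Let $C_1$ be a sufficiently large constant.

\emph{The bound of Theorem~\ref{thm:main}.}
Take $\gamma=1$ and $\beta=\lceil C_1\lambda^4\rceil$. Then $\Lambda=O(\lambda L^4)$, so $w'=O(W\log\lambda)$ and $t_uw'=O(\lambda^2L^2)$. For small $c_0$, the upper bounds assumed on $\rho$ and $\Lambda$ hold. Lemma~\ref{lem:count} gives
\[
\E\left[\frac{Iw'}{kL}\right]=O\left(\frac{\lambda^2\log\beta}{\beta}\right)\le\frac\eps{100},\qquad
\E\left[\one[\text{regular}]\cdot\frac{kL+Jw'}{kL}\right]=O(\lambda^3\log L).
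\]
By Markov's inequality, (G) holds, and (S) holds with $1/p=O(\lambda^3\log L)$. So the data structure has a price $\kappa=O(\min\{W,\log(\lambda\log L)\})$. As $\ell=\Theta(L/\log\lambda)$, Proposition~\ref{prop:price} gives the trade-off.

For the bound on the maximum, we may assume $t_u\le\log^2n$. Then $\lambda\le2+W$, and both $\log\lambda$ and $\log(\lambda\log L)$ are $O(\log W)$.

\emph{The bound of Theorem~\ref{thm:fast}.}
Take $\beta=2$ and $\gamma=\lfloor2^{\zeta/C_1}\rfloor$. If $\gamma=1$, then $\zeta=O(1)$, and the first part applies with $\lambda\le3$. So let $\gamma\ge2$. Now $\Lambda=O(\gamma L^4)$ and $w'=O(W+\log\gamma)$. The upper bounds on $\rho$ and $\Lambda$ hold because $\zeta\le\log n$. By the definition of $\zeta$,
\[
\frac{t_uw'\log\rho}{L^2}=O\left(\frac{t_uW\zeta+t_u\zeta^2}{C_1L^2}\right)=O(1/C_1).
\]
By Lemma~\ref{lem:count}, the two expectations above are now at most $\eps/100$ and $O(\log L)$. So (S) holds with $1/p=O(\log L)$. Proposition~\ref{prop:price} gives $t_q=\Omega(\gamma L^2/(\log\gamma\cdot\log\log L))$, and $\gamma/\log\gamma=\Omega(2^{\zeta/(2C_1)})$.
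\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:original}]
Set the first $n-BL$ bits of $X$ to zero, and treat those updates as preprocessing. Read the remaining bits as $B$ symbols of $L$ bits each. The resulting function is hard by Lemma~\ref{lem:hard}. A step makes at most $t_u':=t_uL$ probes, and we define $\Lambda$ using $t'_u$.

Fix $\tau=B$ and $\gamma=1$. Every execution is regular, with $J\le kt_u'$ and, by \eqref{eq:suffix}, $I\le2kt_u'/\beta$. Since $t_uw'=O(\nu^2)$, both (S) and (G) hold with $\beta=1/p=\lceil C_1\nu^2\rceil$. Apply Proposition~\ref{prop:price}.
\end{proof}

\appendix

\section{Optimality of the Lifting Theorem}

We prove Theorem~\ref{thm:optimal}. The idea is that each batch of updates adds a sketch of itself to the mailboxes of later batches. Sketches from very different distances share the same space, so that one reading of a mailbox serves all scales.

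We may assume $w\le L$, by ignoring the other bits of each cell. Identify $[B]$ with the field $\F_B$, and set
\[
\alpha:=\lceil W^{1/8}\rceil,\quad R:=8\alpha^2,\quad s:=\lceil B^{0.16}\rceil,\quad D:=8Rs,\quad v:=\min\{w,\lceil\log\alpha\rceil\}.
\]

\paragraph{Mailboxes}
Cut the steps into \emph{batches} of length $s$. The symbols of batch $a$ are the coefficients of a polynomial $p_a$ of degree less than $s$. Split an initial segment of the nonnegative integers into consecutive intervals $P_1,\dots,P_s$ with $|P_d|=\lceil Rs/d\rceil\le2Rs/d$. Their total length is $O(RsL)<B$, so we may also regard these integers as distinct field elements.

Each batch has a \emph{mailbox} in $\F_B^D$, initially zero. For every $d\le s$ and $i\in P_d$, batch $a$ adds $p_a(i)$ to coordinate $i\bmod D$ of the mailbox of batch $a+d$.

\paragraph{The Function}
Fix a code that maps a mailbox to $\alpha^2DL$ letters of $v$ bits, such that distinct codewords agree in at most a $2^{-v}+1/\alpha$ fraction of the positions. A random code has this property with positive probability. Indeed, there are fewer than $2^{2DL}$ pairs, and each fails with probability at most $e^{-2DL}$ by Fact~\ref{fact:hoeffding}.

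A \emph{level} is an integer $j\ge0$ with $\alpha^j\le B^{0.14}$. Let $Y_j(u)$ be the concatenation of the encoded mailboxes of the last $\alpha^j$ complete batches, padded with zeros if there are fewer. It has at most $B$ positions. Put
\[
\delta:=2^{-v}+2/\alpha\le\min\{3/4,\ 5\cdot2^{-v}\},\qquad r:=\lceil L/\log(1/\delta)\rceil=O(L/v).
\]
For each level, fix a list of $B^3$ tuples of $r$ positions, such that every set with at most a $\delta$ fraction of the positions contains at most $2B^2$ of the tuples. A random list works, since $\delta^r\le1/B$ and each of the at most $2^B$ sets fails with probability at most $e^{-B^2/3}$.

A row $S$ specifies, for each level $j$, a tuple from the list and a table $T_j:\{0,1\}^{rv}\to\{0,1\}$. It has $B^{O(1)}$ bits. The \emph{view} at level $j$ is the restriction of $Y_j(u)$ to this tuple. Define
\[
f(S,u):=\bigoplus_jT_j(\text{view at level }j).
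\]

\paragraph{The Data Structure}
Each step stores its symbol. The last step of a batch reads the symbols of the batch and makes the $O(RsL)$ additions to later mailboxes. It then reads its own mailbox and stores the encoding.

If $w\ge\log L$, store mailbox coordinates in binary. Otherwise, split a coordinate into pieces of $e:=\lceil\frac12\log L\rceil$ bits. Represent a piece by a bit array indexed by $\{0,1\}^e$, whose value is the XOR of the indices that hold a one. Adding to a piece toggles one bit. In both cases, adding to a coordinate takes $O(L/W)$ probes, and reading it takes $O(L^{3/2})$. Hence
\[
t_u=O\big(RL^2/W+RL^{3/2}+\alpha^2RL\big)=O\big(L^2/W^{3/4}+L^{7/4}\big)=O\big((L/\log W)^2\big).
\]
At each of the $O(L/\log\alpha)$ levels, the query reads the $3L$-bit index of a tuple, $r$ letters and one table entry. So $t_q=O(L^2/(v\log\alpha))$, which is the claimed bound.

\paragraph{Hardness}
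Take $S$ uniform, $g_A=f$ and $\theta=1/2$. Conditions (i) and (ii) are immediate. For (iii), fix an epoch $A$ and the symbols outside it. Put $\Delta:=(y+k/2)/s$, so that $4\le\Delta\le B^{0.14}$, and choose the level $j$ with $\alpha^j\le\Delta/4<\alpha^{j+1}$.

Call the batches contained in the older half of $A$ \emph{senders}. They cover at least $k/3$ steps. Call the last $\alpha^j$ complete batches \emph{receivers}. The distance $d$ from a sender to a receiver lies in $[\Delta/2,2\Delta]$, and $2\Delta\le s$. The intervals $P_d$ for these distances are consecutive and have total length at most $2\Delta\cdot4Rs/\Delta=D$. So all values that the senders add to one receiver go to distinct coordinates.

Suppose that we know all symbols outside the senders, and the mailboxes of at least a $1/\alpha$ fraction of the receivers. Subtracting the known contributions, we obtain for each sender at least
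\[
\alpha^{j-1}\cdot\frac{Rs}{2\Delta}\ \ge\ \frac{\Delta}{4\alpha^2}\cdot\frac{Rs}{2\Delta}\ =\ s
\]
values of its polynomial at distinct points. This determines all the senders.

Forbid $x$ if, for some predecessor $x'$, at least a $1/\alpha$ fraction of the receivers have equal mailboxes under $x$ and $x'$. Such an $x$ is determined by $x'$, that set of receivers, and the symbols of $x$ outside the senders. So at most $N2^{\alpha^j}B^{2k/3}\le B^{3k/4}$ points are forbidden.

In an admissible sequence, the strings $Y_j$ of any two points agree in at most a $\delta$ fraction of the positions. Their views at level $j$ are therefore equal with probability at most $2/B$. Call $x_i$ \emph{fresh} if its view differs from those of all its predecessors. This fails with probability at most $2N/B\le\eta$.

Condition on the tuples and on all tables other than $T_j$. The values of $f$ at the fresh points are then independent uniform bits. Let $\xi_i$ be that value if $x_i$ is fresh, and an independent fair coin otherwise. This is the coupling required by Definition~\ref{def:spread}, so $f$ is hard. Theorem~\ref{thm:lifting} supplies the matching lower bound for $w\ge\log\log\log n$, which completes the proof of Theorem~\ref{thm:optimal}. \qed

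\end{document}
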